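\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{\Large\bf A Bernstein Theorem for Absolute Minimizers\\
and the Eikonal Equation of Diffusion Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two problems on the intrinsic geometry of a diffusion matrix $A$.

First, let $A$ be smooth and let $u$ be an absolute minimizer of the associated
$L^\infty$-variational problem, of class $C^{1,\alpha}$ for some $\alpha>1/2$.
We prove that
(i) $\log|\nabla u|$ obeys a Lipschitz bound that depends only on a lower
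curvature bound for the intrinsic distance and on the distance to the boundary;
(ii) on $\R^n$ every such entire infinity harmonic function is affine, with no
growth assumption, which extends Aronsson's planar theorem for $C^2$ solutions to
all dimensions; more generally, a complete space of nonnegative curvature that
carries a nonconstant $u$ splits off a line;
(iii) in Euclidean domains such functions satisfy a dimension-free interior
$C^{1,1/2}$ estimate, and $1/2$ is the best exponent even for smooth solutions.

Second, for measurable $A$ we show that the Eikonal equation does not imply the
coincidence of the intrinsic distance and differential structures. This answers
a question of Koskela, Shanmugalingam and Zhou.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain and let $A$ be a measurable, symmetric,
locally uniformly elliptic matrix field on $\Omega$. Put
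$H(x,\xi)=\langle A(x)\xi,\xi\rangle$. The \emph{intrinsic distance} of $A$ is
\[
d_A(x,y)=\sup\{u(x)-u(y):\ u\in C(\Omega)\cap W^{1,2}_{\rm loc}(\Omega),\
H(\cdot,Du)\le1\text{ a.e.}\}.
\]
A locally Lipschitz function $u$ is an \emph{absolute minimizer} if
\[
\|H(\cdot,Du)\|_{L^\infty(V)}\le\|H(\cdot,Dv)\|_{L^\infty(V)}
\]
for all open $V\Subset\Omega$ and all $v\in \Lip(V)\cap C(\overline V)$ with $v=u$
on $\partial V$. Koskela, Shanmugalingam and Zhou \cite{ksz} proved that absolute
minimizers depend on $A$ only through $d_A$, and raised the problem of their
regularity. If $A$ is smooth, then $d_A$ is the distance of the Riemannian metric
$g=A^{-1}$ and $H(\cdot,Du)=|\nabla u|^2_g$, so the definition makes sense on any
Riemannian manifold. In that setting absolute minimizers are the viscosity
solutions of
\begin{equation}\label{e:inf}
\Delta_\infty u=\Hess u\,(\nabla u,\nabla u)=0,
\end{equation}
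called \emph{infinity harmonic} functions; see \cite{j93,y06b}.

Much is now known about how regular these functions must be. For $A=I_n$ they are
$C^{1,\alpha}$ for some $\alpha>0$, by Savin \cite{s05} and Evans--Savin
\cite{es08} when $n=2$ and by the recent preprint \cite{oai} when $n\ge3$.
Everywhere differentiability was proved earlier by Evans--Smart \cite{es11}, and
for $A\in C^{1,1}$ in \cite{swz}. Xu \cite{xu} has obtained $C^{1,1/3}$ regularity
in the plane, together with a fine structure theory. Aronsson's example
$|x_1|^{4/3}-|x_2|^{4/3}$ shows that the exponent $1/3$ cannot be raised.

Our first subject is the opposite question: how regular can a nontrivial absolute
minimizer be? Aronsson \cite{a68} found that in the plane a nonconstant $C^2$
solution has no critical points, and that an entire $C^2$ solution is affine. For
$n\ge3$, Evans \cite{e93} proved a Harnack inequality for $|\nabla u|$ when
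$u\in C^4$, by differentiating the equation repeatedly; this yields both
statements for $C^4$ solutions. Yu \cite{y06a} excluded critical points for $C^2$
solutions, and Hong--Zhao \cite{hz} showed that entire $C^2$ solutions with bounded
gradient are affine. Splitting theorems on manifolds under growth assumptions
appear in \cite{ammp}. Without a growth assumption, we know of no proof of
Aronsson's Bernstein-type theorem for $C^2$ solutions in any dimension $n\ge 3$.

We prove it in every dimension and with far less regularity. Write
$u\in C^{1,1/2+}$ if each point has a neighborhood in which $u$ is $C^{1,\alpha}$
for some $\alpha>1/2$. Let $u\in C^{1,1/2+}$ be a nonconstant absolute minimizer
on a connected Riemannian manifold $M$, for instance $M=(\Omega,A^{-1})$.

\begin{enumerate}
\item[(i)] The function $|\nabla u|$ is positive and $C^1$. If
$\overline B(o,R)$ is compact and the sectional curvature is at least $-K$ on it,
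where $K\ge0$, then for $0<\ep\le1$
\[
\big|\nabla\log|\nabla u|\big|^2(o)\le(1+\ep)K+\Big(\frac{500}{\ep R}\Big)^2;
\]
see Theorems \ref{t:cons} and \ref{t:two}. Neither the dimension nor any norm of
$u$ enters this bound.

\item[(ii)] If $M$ is complete with sectional curvature at least $-K$, then
$|\nabla\log|\nabla u||\le\sqrt K$, and this is sharp. If $K=0$, then
$M=\R\times M'$ and $u$ is an affine function of the first factor. In particular,
\emph{every infinity harmonic function in $C^{1,1/2+}(\R^n)$ is affine}; see
Theorem \ref{t:bern}.

\item[(iii)] If $M$ is a Euclidean domain, then $u$ satisfies an interior
$C^{1,1/2}$ estimate with an absolute constant. No larger exponent is possible,
even for smooth solutions; see Theorem \ref{t:half} and Proposition \ref{p:sharp}.
\end{enumerate}

The proofs have two parts. Theorem \ref{t:cons} says that above the exponent
$1/2$, the quantity $|\nabla u|$ is conserved along gradient lines and its
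gradient determines their curvature. The counting of exponents there is in the
spirit of Onsager's conjecture \cite{cet}. Theorem \ref{t:two} then replaces
Evans's computation by a maximum principle for the two-point function
\[
\frac{(u(a)-u(b))^2}{|\nabla u(a)|\,|\nabla u(b)|\,d(a,b)^2}.
\]
We move $a$ and $b$ along gradient lines in such a way that only $d(a,b)$ changes.
No second derivative of $u$ is needed, and the twisting of gradient lines, which
is the new feature when $n\ge3$, has a favorable sign. The quotient is modeled on
the two-point distortion used in the theory of the Schwarzian derivative. For
two-point maximum principles in general see \cite{an}. The device of adding a
linear variable to remove critical points is also used in \cite{oai}.

Two limitations should be stated. Aronsson's example shows that (i) and (ii) fail
for $C^{1,1/3}$ solutions, and we do not decide the range $1/3<\alpha\le1/2$. We
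also do not settle whether all infinity harmonic functions are $C^{1,1/3}$ when
$n\ge3$.

Our second subject is Sturm's question \cite{s97} whether $d_A$ determines the
diffusion. As in \cite{ksz}, the intrinsic distance and differential structures
\emph{coincide} if $H(\cdot,Du)=(\Lip_{d_A}u)^2$ almost everywhere for all
Lipschitz $u$, where $\Lip_{d_A}u$ is the pointwise Lipschitz constant.
Coincidence implies the \emph{Eikonal equation}: for each $y$, we have
$H(\cdot,Dd_A(\cdot,y))=1$ almost everywhere. The converse is left open in
\cite[Section 2]{ksz}.

\begin{enumerate}
\item[(iv)] For every $n\ge2$ there is a scalar diffusion matrix on $\R^n$ that
satisfies the Eikonal equation and for which coincidence fails; see Theorem
\ref{t:eik}.
\end{enumerate}

We use the following conventions. In Sections \ref{s2}--\ref{s4}, $(M,g)$ is a
smooth connected Riemannian manifold without boundary, not necessarily complete,
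with distance $d$. For $u\in C^1(M)$ we set
\[
S=|\nabla u|,\qquad E=S^2/2,\qquad \nu=\nabla u/S\quad\text{where }S>0.
\]
The letter $C$ denotes constants that may change from line to line. In Section
\ref{s2} they may depend on $u$, $g$ and a compact set.

\section{Case $u\in C^{1,1/2+}$: conservation of $|\nabla u|$}\label{s2}

A \emph{streamline} of $u\in C^1(M)$ is a $C^1$ curve $\gamma$ with
$\dot\gamma=\nabla u(\gamma)$ along which $S$ is constant. Constant curves at
critical points are included. We call $u$ \emph{conservative} if $E\in C^1(M)$ and
through every point there passes a $C^2$ streamline with
\begin{equation}\label{e:acc}
\nabla_{\dot\gamma}\dot\gamma=\nabla E(\gamma).
\end{equation}
Note that then $\langle\nabla E,\nabla u\rangle=0$. Every $C^2$ solution of
\eqref{e:inf} is conservative.

\begin{thm}\label{t:cons}
Every absolute minimizer $u\in C^{1,1/2+}$ is conservative.
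\end{thm}

The statement is local, so we assume $u\in C^{1,\alpha}$ with $1/2<\alpha\le1$.
For small $r$ put
\[
S^\pm_r(x)=\frac1r\max_{y\in\overline B(x,r)}\pm\big(u(y)-u(x)\big).
\]
We use minimality only through comparison with cones
(\cite{ceg}, \cite[Section 4]{ksz}):
\begin{equation}\label{e:cone}
\pm\big(u(y)-u(x)\big)\le S^\pm_r(x)\,d(x,y)\qquad\text{for }y\in\overline B(x,r).
\end{equation}
Thus $S_r^\pm(x)$ is nondecreasing in $r$, and it tends to $S(x)$ as $r\to0$.
To prove Theorem \ref{t:cons} we first construct streamlines.

\begin{lem}\label{l:step}
Let $F$ be a compact set on which $S>0$. There are $h_0>0$ and $C$ with the
following property. Let $x\in F$ and $0<h\le h_0$, and let $y$ maximize $u$ on
$\overline B(x,h)$. Then $d(x,y)=h$, the unit speed geodesic $\sigma$ from $x$ to
$y$ satisfies $|\dot\sigma-\nu(\sigma)|\le Ch^\alpha$, and
\[
S(x)\le S(y)\le S(x)+Ch^{2\alpha}.
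\]
\end{lem}

\begin{proof}
Since $S>0$ near $F$, the point $y$ lies on $\partial B(x,h)$ and
$\nu(y)=\dot\sigma(h)$. The H\"older continuity of $\nu$ gives the bound on
$\dot\sigma-\nu(\sigma)$.

Let $z$ minimize $u$ on $\overline B(y,h)$. Then $z\in\partial B(y,h)$ and
$-\nu(z)$ is the outer normal at $z$. In normal coordinates at $y$ we therefore
have $x=-h\nu(y)$ and $z=-h\nu(y)+O(h^{1+\alpha})$. So $x$ and $z$ are joined by an
arc of $\partial B(y,h)$ of length at most $Ch^{1+\alpha}$. Along this arc the
tangential part of $\nabla u$ is at most $Ch^\alpha$. Hence
$u(x)-u(z)\le Ch^{1+2\alpha}$, that is,
\begin{equation}\label{e:back}
S^-_h(y)\le S^+_h(x)+Ch^{2\alpha}.
\end{equation}
By \eqref{e:cone} we have $u(y)-u(\sigma(h/2))\le \frac h2S_h^-(y)$. Consequently
\[
S^+_{h/2}(x)\ge\frac{u(\sigma(h/2))-u(x)}{h/2}\ge 2S^+_h(x)-S^-_h(y)
\ge S^+_h(x)-Ch^{2\alpha}.
\]
Summing this over the radii $2^{-j}h$ gives $S^+_h(x)\le S(x)+Ch^{2\alpha}$. With
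\eqref{e:back} we get $S(y)\le S^-_h(y)\le S(x)+Ch^{2\alpha}$.

Finally, $u(\sigma(t))\le u(x)+tS^+_h(x)$ for $0\le t\le h$, with equality at
$t=h$. So $S(y)\ge S^+_h(x)\ge S(x)$.
\end{proof}

\begin{lem}\label{l:stream}
Through every point there passes a streamline. It can be continued in both time
directions as long as it stays in a compact set.
\end{lem}

\begin{proof}
At a critical point take the constant curve. At any other point, iterate Lemma
\ref{l:step} with step $h$. This gives a broken geodesic of length comparable to a
fixed small constant. Its velocity is within $Ch^\alpha$ of $\nu$, and $S$ varies
by at most $Ch^{2\alpha-1}$ over its vertices. As $h\to0$, a subsequence converges
to an integral curve of $\nu$ on which $S$ is constant. After a linear change of
time it is a streamline. For negative times use $-u$. Since $S$ keeps its positive
value, the construction can be restarted at either endpoint.
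\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cons}]
We work in a compact part of a chart, with Euclidean norms and dot products. Put
$\beta=\alpha-1/2$ and $L(x,v)=\frac12g_{ij}(x)v^iv^j$. Along any streamline,
\[
L(\gamma,\dot\gamma)=E(\gamma),\qquad L_v(\gamma,\dot\gamma)=Du(\gamma),\qquad
\frac d{dt}u(\gamma)=2E(\gamma).
\]
Fix a streamline $\gamma$ with $\gamma(0)=x$, and set
\[
p(t)=Du(\gamma(t)),\qquad m(t)=L_x(\gamma(t),\dot\gamma(t)),\qquad
q(t)=p(t)-p(0)-\int_0^tm,
\]
and $\omega(\tau)=\max_{|t|\le\tau}|q(t)|$. Below, $0<\tau\le\tau_0$, where
$\tau_0$ is small. Both $\tau_0$ and all constants are locally uniform in $x$.

\emph{Step 1.} We claim that for $|t|\le\tau$ and $|z|\le\tau^2$,
\begin{equation}\label{e:key}
\big|t\,\big(E(x+z)-E(x)\big)-q(t)\cdot z\big|
\le C\big(\omega(\tau)+\tau\big)\tau^{2+2\beta}.
\end{equation}
Let $\tilde\gamma$ be a streamline with $\tilde\gamma(0)=x+z$. Put
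$Z=\tilde\gamma-\gamma$ and $D=E(x+z)-E(x)$. Since $|\dot Z|\le C|Z|^\alpha$, a
continuity argument shows that on $[-\tau,\tau]$
\[
|Z|\le2\tau^2,\qquad |\dot Z|\le C\tau^{2\alpha},\qquad
|Z-z|\le C\tau^{1+2\alpha}=C\tau^{2+2\beta}.
\]
The function $u(\tilde\gamma)-u(\gamma)$ has derivative $2D$ and equals
$p\cdot Z+O(\tau^{2+2\alpha})$. Hence
\[
2tD=p(t)\cdot Z(t)-p(0)\cdot z+O(\tau^{2+2\alpha}).
\]
On the other hand, expanding $L$ gives
$D=m\cdot Z+p\cdot\dot Z+O(\tau^{4\alpha})$ at every time. Integrate this over
$[0,t]$ and subtract, noting that $1+4\alpha\ge2+2\alpha$:
\[
tD=\big(p(t)-p(0)\big)\cdot Z(t)-\int_0^t\big(p-p(0)\big)\cdot\dot Z
-\int_0^tm\cdot Z+O(\tau^{2+2\alpha}).
\]
We have $|p-p(0)|\le\omega(\tau)+C\tau$. So dropping the first integral and
replacing $Z$ by $z$ costs at most $C(\omega(\tau)+\tau)\tau^{2+2\beta}$. Also
$\tau^{2+2\alpha}=\tau\cdot\tau^{2+2\beta}$. This proves \eqref{e:key}.

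\emph{Step 2.} Use \eqref{e:key} at the times $t$ and $\tau$ to eliminate $D$, and
take the supremum over $|z|\le\tau^2$. This gives
\[
\Big|q(t)-\frac t\tau q(\tau)\Big|\le C\big(\omega(\tau)+\tau\big)\tau^{2\beta}
\qquad\text{for }|t|\le\tau .
\]
If $\tau_0$ is small, it follows that $\omega(\tau)\le2|q(\tau)|+\tau$. Thus
$v(t)=q(t)/t$ satisfies
\[
|v(t)-v(\tau)|\le C\big(1+|v(\tau)|\big)\tau^{2\beta}
\qquad\text{for }\tau/2\le|t|\le\tau .
\]
Since $\beta>0$ and $|v(\tau_0)|\le C$, dyadic iteration shows first that $v$ is
bounded. It then shows that there is $v_0$ with $|v(t)-v_0|\le C|t|^{2\beta}$ for
$0<|t|\le\tau_0$.

\emph{Step 3.} Take $t=\tau=|z|^{1/2}$ in \eqref{e:key}. By Step 2,
\[
|E(x+z)-E(x)-v_0\cdot z|\le C|z|^{1+\beta}.
\]
As $C$ is locally uniform, $E\in C^{1,\beta}_{\rm loc}$, and $DE(x)=v_0=q'(0)$. Any
point of $\gamma$ may serve as its initial point, so
\[
\frac d{dt}L_v(\gamma,\dot\gamma)-L_x(\gamma,\dot\gamma)=DE(\gamma)
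\]
at all times. The right side is continuous. Hence $\gamma\in C^2$, and this
equation is \eqref{e:acc} written in coordinates.
\end{proof}

\section{A two-point inequality for conservative functions}\label{s3}

In this section $B=B(o,R)$, the closed ball $\{d(o,\cdot)\le R\}$ is compact, and
the sectional curvature is at least $-K$ on it, where $K\ge0$. Fix $0<\ep\le1$.
With $\rho=d(o,\cdot)$, define on $B$
\[
w=\frac{(1+\ep)K}{12}+\Lambda f,\qquad f=\frac{R^2}{(R^2-\rho^2)^2},\qquad
\Lambda=\Big(\frac{144}\ep\Big)^2 .
\]

\begin{thm}\label{t:two}
Let $u$ be conservative on $M$. Then for all distinct $a,b\in B$,
\begin{equation}\label{e:two}
\big(u(a)-u(b)\big)^2\Big(\frac1{d(a,b)^2}-\frac{w(a)+w(b)}2\Big)\le S(a)S(b).
\end{equation}
Moreover, either $u$ is constant, or $S>0$ on $M$ and
\begin{equation}\label{e:grad}
|\nabla\log S|^2(o)\le12\,w(o)\le(1+\ep)K+\Big(\frac{500}{\ep R}\Big)^2 .
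\end{equation}
\end{thm}

Distance functions need not be smooth, so we use upper barriers. For a pair
$a\ne b$ in $B$ write
\[
\ell=d(a,b),\qquad W=\frac{w(a)+w(b)}2,\qquad \theta=\ell^2W .
\]

\begin{lem}\label{l:bar}
Suppose that $\theta<1$.

{\rm(i)} Near each $x\in\{a,b\}$ there is a smooth $\tilde w\ge w$ with
$\tilde w(x)=w(x)$ such that, at $x$,
\[
|\nabla\tilde w|\le\frac\ep{12}W^{3/2},\qquad \Hess\tilde w\le\frac\ep3W^2g .
\]

{\rm(ii)} There is a minimizing unit speed geodesic in $B$ from $b$ to $a$. Let
$T_b$ and $T_a$ be its tangents at the endpoints. Near $(a,b)$ there is a smooth
$\tilde\ell\ge d$ with $\tilde\ell(a,b)=\ell$ such that, at $(a,b)$, we have
$\nabla\tilde\ell=(T_a,-T_b)$ and, for every $X=(X_a,X_b)$,
\[
\frac2{\ell^3}\Hess\tilde\ell\,(X,X)\le
\frac4{\ell^4}\Big(1+\frac{\theta+\theta^2}{1+\ep}\Big)\big(|V_a|^2+|V_b|^2\big).
\]
Here $V_x$ is the component of $X_x$ orthogonal to $T_x$.
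\end{lem}

\begin{proof}
(i) By Hessian comparison and Calabi's trick, $\rho^2$ has a smooth upper barrier
at $x$ whose gradient has length $2\rho$ and whose Hessian is at most
$(3+2\sqrt KR)g$. Substituting it in $f$ gives a barrier $\tilde f$ with
\[
|\nabla\tilde f|\le4f^{3/2},\qquad
\Hess\tilde f\le\big(30f^2+4\sqrt Kf^{3/2}\big)g\qquad\text{at }x .
\]
Now $\Lambda f(x)\le2W$ and $K\le12W$. So the corresponding $\tilde w$ satisfies
$|\nabla\tilde w|\le12\Lambda^{-1/2}W^{3/2}$ and
$\Hess\tilde w\le48\Lambda^{-1/2}W^2g$, as claimed.

(ii) Since $f\ge\frac14(R-\rho)^{-2}$, we have
$\ell^2<2/w(a)<(R-\rho(a))^2$. Hence a minimizing geodesic $\sigma$ from $b$ to $a$
exists and lies in $B$. Given small $X_a,X_b$, let $X(s)$ be their linear
interpolation in a parallel frame along $\sigma$. Define
$\tilde\ell(\exp_aX_a,\exp_bX_b)$ to be the length of
$s\mapsto\exp_{\sigma(s)}X(s)$. The first variation formula gives the gradient.

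The normal part of $X(s)$ is $V(s)=V_0+(2s/\ell-1)V_1$, where
$|V_0|^2+|V_1|^2=\frac12(|V_a|^2+|V_b|^2)$. By the second variation formula,
\[
\Hess\tilde\ell\,(X,X)\le\int_0^\ell\big(|V'|^2+K|V|^2\big)
=\Big(\frac4\ell+\frac{K\ell}3\Big)|V_1|^2+K\ell|V_0|^2 .
\]
Therefore
\[
\frac2{\ell^3}\Hess\tilde\ell\,(X,X)\le\frac1{\ell^4}
\max\Big\{4+\frac{K\ell^2}3,\ K\ell^2\Big\}\big(|V_a|^2+|V_b|^2\big).
\]
Finally, $K\ell^2\le12\theta/(1+\ep)$ and $12\theta-4\le4(\theta+\theta^2)$. So the
maximum is at most $4+4(\theta+\theta^2)/(1+\ep)$.
\end{proof}

The next lemma is the main step.

\begin{lem}\label{l:main}
If $u$ is conservative and $S>0$ on $M$, then \eqref{e:two} holds.
\end{lem}

\begin{proof}
For distinct $a,b\in B$ put
\[
N=\ell^{-2}-W=\frac{1-\theta}{\ell^2},\qquad \delta=u(a)-u(b),\qquad
\Phi=\frac{\delta^2N}{S(a)S(b)} .
\]
Suppose that $\sup\Phi>1$. We derive a contradiction in four steps.

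\emph{Step 1: a maximum point.} If $a_j$ and $b_j$ tend to the same point of
$\overline B$, then $\limsup\Phi(a_j,b_j)\le1$, because $u\in C^1$ and $S>0$. If
they tend to distinct points and one of these lies on $\partial B$, then $N<0$
eventually. So $\Phi$ attains its supremum at some pair $a\ne b$ in $B$. There
$0<\theta<1$, and by symmetry we may assume $\delta>0$.

Let $\tilde N$ be obtained from $N$ by using the barriers of Lemma \ref{l:bar}.
Then $\tilde N\le N$, with equality at $(a,b)$. Hence the $C^1$ function
\[
(a',b')\longmapsto\frac{(u(a')-u(b'))^2\,\tilde N(a',b')}{S(a')S(b')}
\]
has a local maximum at $(a,b)$.

\emph{Step 2: first order conditions.} Let $k=\nabla\log S$, and recall that
$k\perp\nu$. We use subscripts for values at $a$ and $b$. The vanishing of the
gradient reads
\begin{equation}\label{e:first}
\begin{aligned}
\nabla_a\tilde N&=-\frac2{\ell^3}T_a-\frac12\nabla\tilde w(a)
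=N\Big(k_a-\frac{2S_a}\delta\nu_a\Big),\\
\nabla_b\tilde N&=\phantom{-}\frac2{\ell^3}T_b-\frac12\nabla\tilde w(b)
=N\Big(k_b+\frac{2S_b}\delta\nu_b\Big).
\end{aligned}
\end{equation}
For $x\in\{a,b\}$ let $\phi_x\in[0,\pi]$ be the angle between $T_x$ and $\nu_x$,
and put $\mu_x=\ell^{-1}\sin\phi_x$.

The components of \eqref{e:first} orthogonal to $\nu_x$ give
$N|k_x|\ge2\ell^{-2}\mu_x-\frac12|\nabla\tilde w(x)|$. Hence
\[
N^2|k_x|^2\ge4\ell^{-4}\mu_x^2-2\ell^{-2}\mu_x|\nabla\tilde w(x)| .
\]
Since $1/N\ge\ell^2(1+\theta+\theta^2)$ and $1+\theta+\theta^2\le3$, Lemma
\ref{l:bar}(i) yields
\begin{equation}\label{e:gain}
N|k_x|^2\ge\frac4{\ell^2}(1+\theta+\theta^2)\mu_x^2-\frac\ep2W^{3/2}\mu_x .
\end{equation}

The components of \eqref{e:first} along $\nu_x$ give
\[
|\cos\phi_x|\le\frac{N\ell^3S_x}\delta+\frac{\ell^3}4|\nabla\tilde w(x)|
\le\frac{N\ell^3S_x}\delta+\frac\theta2 .
\]
Choose $x_*\in\{a,b\}$ with $S_{x_*}=\min\{S_a,S_b\}$. Because $\Phi>1$,
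\[
\Big(\frac{N\ell^3S_{x_*}}\delta\Big)^2\le\frac{N^2\ell^6S_aS_b}{\delta^2}
=\frac{(1-\theta)^3}\Phi<(1-\theta)^2 .
\]
Thus $|\cos\phi_{x_*}|\le1-\theta/2$. So $\sin^2\phi_{x_*}\ge\theta/2$, that is,
\begin{equation}\label{e:mu}
\mu_{x_*}^2\ge W/2 .
\end{equation}

\emph{Step 3: second variation along streamlines.} Take $C^2$ streamlines through
$a$ and $b$ that satisfy \eqref{e:acc}. Rescale time so that $u$ increases at unit
rate along each, and call the curves $a(t)$ and $b(t)$. At $x\in\{a,b\}$ the
velocity is $X_x=\nu_x/S_x$ and the covariant acceleration is $k_x/S_x^2$.

The quantities $u(a(t))-u(b(t))$, $S(a(t))$ and $S(b(t))$ are constant in $t$.
Therefore the $C^2$ function $t\mapsto\tilde N(a(t),b(t))$ has a local maximum at
$t=0$. By \eqref{e:first} we have
$\langle\nabla_x\tilde N,k_x\rangle=N|k_x|^2$, so
\begin{equation}\label{e:second}
0\ge\Hess\tilde N(X,X)+\sum_{x\in\{a,b\}}\frac{N|k_x|^2}{S_x^2}.
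\end{equation}
Now $\Hess(\tilde\ell^{-2})\ge-2\ell^{-3}\Hess\tilde\ell$ and
$|V_x|=\ell\mu_x/S_x$. So Lemma \ref{l:bar} gives
\[
\Hess\tilde N(X,X)\ge-\sum_{x\in\{a,b\}}\frac1{S_x^2}
\Big[\frac4{\ell^2}\Big(1+\frac{\theta+\theta^2}{1+\ep}\Big)\mu_x^2
+\frac\ep6W^2\Big].
\]

\emph{Step 4: conclusion.} Insert the last bound and \eqref{e:gain} in
\eqref{e:second}. Since
\[
\frac4{\ell^2}(\theta+\theta^2)\frac\ep{1+\ep}\ge2\ep W,
\]
we obtain
\[
0\ge\ep W\sum_{x\in\{a,b\}}\frac1{S_x^2}
\Big(2\mu_x^2-\frac12W^{1/2}\mu_x-\frac W6\Big)
>\ep W\sum_{x\in\{a,b\}}\frac1{S_x^2}\Big(\mu_x^2-\frac W4\Big).
\]
The second inequality uses $\frac12W^{1/2}\mu_x\le\mu_x^2+W/16$. By \eqref{e:mu},
the last sum is at least
\[
\frac W4\Big(\frac1{\min\{S_a,S_b\}^2}-\frac1{\max\{S_a,S_b\}^2}\Big)\ge0 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Assume first that $S>0$ on $M$, so that \eqref{e:two} holds by Lemma \ref{l:main}.
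Let $c$ be a streamline satisfying \eqref{e:acc}, parametrized by arc length, with
$c(0)=o$. Its curvature at $o$ is $\kappa=|\nabla\log S|(o)$. We have
\[
d\big(c(s),c(-s)\big)^2\le4s^2\Big(1-\frac{\kappa^2s^2}3+o(s^2)\Big).
\]
This is the Euclidean expansion of the chord of a $C^2$ curve, applied in normal
coordinates at $o$. The metric does not affect it: both the curve and its straight
chord satisfy $|x\wedge\dot x|=O(s^2)$, so by the Gauss lemma their Riemannian and
Euclidean speeds agree up to a factor $1+O(s^4)$.

Apply \eqref{e:two} to $a=c(s)$ and $b=c(-s)$. Then $S(a)=S(b)=S(o)$ and
$u(a)-u(b)=2sS(o)$. We get
\[
\frac1{4s^2}+\frac{\kappa^2}{12}+o(1)\le\frac1{d(a,b)^2}\le\frac1{4s^2}+w(o)+o(1),
\]
which proves \eqref{e:grad}.

In general, let $\lambda>0$ and put $U(x,y)=u(x)+\lambda y$ on $M\times\R$. This
function is conservative, with streamlines $(\gamma(t),y+\lambda t)$. Its gradient
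has length $S_\lambda=(S^2+\lambda^2)^{1/2}>0$. The ball of radius $R$ about
$(o,0)$ satisfies our standing assumptions with the same $K$. So \eqref{e:two} and
\eqref{e:grad} hold with $S_\lambda$ in place of $S$. Letting $\lambda\to0$ gives
\eqref{e:two}.

Applying the estimate for $S_\lambda$ on small balls shows that the functions
$\log S_\lambda$ are locally Lipschitz on $M$, uniformly in $\lambda$. As $M$ is
connected, $S$ vanishes everywhere or nowhere. In the second case \eqref{e:grad}
has already been proved.
\end{proof}

\section{The Bernstein theorem and the optimal a priori estimate}\label{s4}

\begin{thm}\label{t:bern}
Let $M$ be complete with sectional curvature at least $-K$, where $K\ge0$. Let
$u\in C^{1,1/2+}$ be a nonconstant absolute minimizer on $M$.

{\rm(i)} We have $\big|\nabla\log|\nabla u|\big|\le\sqrt K$ on $M$.

{\rm(ii)} If $K=0$, then $M$ is isometric to a product $\R\times M'$ on which
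$u(s,y)=c_0+c_1s$. In particular, if $M=\R^n$, then $u$ is affine.
\end{thm}

\begin{proof}
By Theorem \ref{t:cons}, $u$ is conservative. To get (i), let $R\to\infty$ and then
$\ep\to0$ in \eqref{e:grad}.

If $K=0$, then $S$ is constant, and we may assume $S=1$. By Lemma \ref{l:stream}
and completeness there is a streamline $\gamma:\R\to M$. After subtracting a
constant, $u(\gamma(t))=t$. Since $u$ is $1$-Lipschitz, $\gamma$ is a line. By
Toponogov's splitting theorem \cite{ce}, a complete manifold of nonnegative
sectional curvature that contains a line is a product along it. So
$M=\R\times M'$ with $\gamma(t)=(t,y_0)$. Now
\[
|u(s,y)-t|\le\big((s-t)^2+d(y,y_0)^2\big)^{1/2}\qquad\text{for all }t .
\]
Letting $t\to+\infty$ and $t\to-\infty$ gives $u(s,y)=s$.
\end{proof}

\begin{thm}\label{t:half}
There is an absolute constant $C$ with the following property. For every $n$ and
every infinity harmonic $u\in C^{1,1/2+}$ on $B(0,4)\subset\R^n$,
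\[
|\nabla u(x)-\nabla u(y)|\le C\,|\nabla u(0)|\,|x-y|^{1/2}
\qquad\text{for }x,y\in B(0,1).
\]
\end{thm}

\begin{proof}
In this proof all constants are absolute. By Theorems \ref{t:cons} and
\ref{t:two} we may assume that $S>0$ and $S(0)=1$, and then
$|\nabla\log S|\le500$ on $B(0,3)$. Thus $S+|\nabla S|\le C$ there, and streamlines
have curvature at most $500$ there.

Let $x\in B(0,2)$ and $|z|=t^2$, with $0<t\le1/2$. Let $c$ be a streamline
parametrized by arc length with $c(0)=x$, and put $a=c(-t)$. We have
$|c(s)-x-s\nu(x)|\le Ct^2$ for $|s|\le t$. So the segment $[a,x+z]$ lies within
distance $Ct^2$ of $c$. Since $S$ is constant on $c$, it follows that
$S\le S(x)+Ct^2$ on this segment.

From $|x-a|\le t$ and $|x-a-t\nu(x)|\le Ct^2$ we get
$|x+z-a|^2\le t^2+2t\,\nu(x)\cdot z+Ct^4$. Hence
$|x+z-a|\le t+\nu(x)\cdot z+Ct^3$. As $u(a)=u(x)-tS(x)$, we conclude that
\[
u(x+z)\le u(a)+\big(S(x)+Ct^2\big)|x+z-a|\le u(x)+\nabla u(x)\cdot z+Ct^3 .
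\]
The same argument applies to $-u$. Therefore
\[
|u(x+z)-u(x)-\nabla u(x)\cdot z|\le C|z|^{3/2}\qquad\text{for }|z|\le1/4 .
\]
Let $x,y\in B(0,1)$ with $r=|x-y|\le1/8$. Comparing the expansions at $x$ and $y$
on $B(x,r)$ gives $|\nabla u(x)-\nabla u(y)|\le Cr^{1/2}$. For $r>1/8$ use
$S\le C$.
\end{proof}

We now show that the constant in Theorem \ref{t:bern}(i) and the exponents in
Theorems \ref{t:cons} and \ref{t:half} are sharp.

\begin{prop}\label{p:sharp}
Let $n\ge2$.

{\rm(i)} Equality holds in Theorem \ref{t:bern}(i) for a smooth absolute minimizer
on hyperbolic space.

{\rm(ii)} On a ball in $\R^n$ there are smooth infinity harmonic functions $u_k$
with uniformly bounded gradients that converge uniformly, as $k\to0$, to an
infinity harmonic function $u_0\in C^{1,1/2}$. Near the center of the ball,
$u_0\notin C^{1,\alpha}$ for any $\alpha>1/2$, and $|\nabla u_0|^2\notin C^1$.
\end{prop}

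\begin{proof}
(i) Take $A=x_n^2I_n$ on $\{x_n>0\}$, so that $K=1$, and let $u=x_1$. Then $S=x_n$
is constant along gradient lines, so $u$ solves \eqref{e:inf}. Moreover
$|\nabla\log S|_g=1$.

(ii) It suffices to treat $n=2$. We use polar coordinates $(r,\vartheta)$ on
$B(e_1,1/2)$. For $0<k<\sqrt3/4$ let $\psi=\psi_k$ and $\varphi=\varphi_k$ solve
\[
r\sin^2\!\psi\;\psi'=\sin\psi\cos\psi-k,\quad \psi(2)=\frac\pi3,\qquad
\frac{\varphi'}\varphi=\frac{k\tan\psi}r,\quad\varphi(2)=1 .
\]
The first equation has two equilibria in $(0,\pi/2)$, and $\pi/3$ lies between
them. So $\psi$ is smooth and increasing on $(0,\infty)$, with values in
$(0,\pi/2)$. Set $u_k=k^{-1}\big(e^{k\vartheta}\varphi(r)-\varphi(1)\big)$. Then
\[
\nabla u_k=S\,(\sin\psi\,e_r+\cos\psi\,e_\vartheta),\qquad
S=\frac{e^{k\vartheta}\varphi}{r\cos\psi},
\]
and
\[
\nu\cdot\nabla\log S
=\frac{k-\sin\psi\cos\psi+r\sin^2\!\psi\;\psi'}{r\cos\psi}=0 .
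\]
Thus $u_k$ is a smooth solution of \eqref{e:inf}.

Let $k\to0$. By continuous dependence, $\psi_k(r)\to\arccos(1/r)$ for $1<r\le2$.
By monotonicity, $\psi_k(r)\to0$ for $r\le1$. Since $0<\psi_k\le\pi/3$ on $(0,2]$,
we also have $\varphi_k\to1$ uniformly on $[1/2,2]$. So the gradients are uniformly
bounded, and $u_k$ converges uniformly to a function $u_0$ with
\[
\nabla u_0=\frac1r\Big(\sqrt{(r^2-1)_+}\;e_r+e_\vartheta\Big),\qquad
|\nabla u_0|=\max\Big\{1,\frac1r\Big\}.
\]
The limit is infinity harmonic by the stability of viscosity solutions. The
remaining claims follow from these formulas.
\end{proof}

\begin{rem}\rm
The results also constrain arbitrary infinity harmonic functions. Let $u$ be one
on a Euclidean domain, and let $G$ be the largest open set on which
$u\in C^{1,1/2+}$. On each component of $G$, either $u$ is constant or
\[
\big|\nabla\log|\nabla u|\big|(x)\le\frac{500}{\operatorname{dist}(x,\partial G)} .
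\]
So a singular point must lie near every place where $\log|\nabla u|$ varies
rapidly.
\end{rem}

\section{The Eikonal equation does not imply coincidence}\label{s5}

The examples in \cite[Section 3]{ksz} are built on a product of Cantor sets and on
a Sierpinski carpet. We use a layered medium instead. Write
$x=(x',x_n)\in\R^{n-1}\times\R$, where $n\ge2$.

\begin{thm}\label{t:eik}
Let $F\subset\R$ be closed, nowhere dense and of positive measure, and let
$0<\delta<1$. Put $A(x)=(1-\delta1_F(x_n))I_n$. Then for every $y\in\R^n$,
\[
H\big(\cdot,Dd_A(\cdot,y)\big)=1\quad\text{almost everywhere}.
\]
However, the function $u(x)=x_1$ satisfies $H(\cdot,Du)<(\Lip_{d_A}u)^2$ on
$\R^{n-1}\times F$.
\end{thm}

\begin{proof}
Let $b=(1-\delta1_F)^{-1}$. The functions admissible in the definition of $d_A$ are
the Lipschitz functions $v$ with $|Dv|^2\le b(x_n)$ almost everywhere. Fix $y$. For
$\xi\in\R^{n-1}$ with $|\xi|\le1$, the function
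\[
v_\xi(x)=\xi\cdot(x'-y')+\int_{y_n}^{x_n}\sqrt{b(s)-|\xi|^2}\,ds
\]
is admissible and vanishes at $y$. Hence $v_\xi\le d_A(\cdot,y)$. We claim that
\begin{equation}\label{e:dist}
d_A(x,y)=\max_{|\xi|\le1}v_\xi(x)\qquad\text{if }x_n>y_n .
\end{equation}

Since $F$ is closed and nowhere dense, $b=1$ on a subset of $[y_n,x_n]$ of positive
measure. So $\xi\mapsto v_\xi(x)$ has infinite inward slope on $|\xi|=1$, and its
maximum is attained at some $\xi$ with $|\xi|<1$. Stationarity at this $\xi$ says
that the Lipschitz curve
\[
\gamma(s)=\Big(y'+\int_{y_n}^s\frac{\xi\,dt}{\sqrt{b(t)-|\xi|^2}},\ s\Big),
\qquad y_n\le s\le x_n,
\]
joins $y$ to $x$. Let $v$ be admissible. By Fubini's theorem, for almost every
horizontal vector $h$,
\[
v(x+h)-v(y+h)\le\int_{y_n}^{x_n}\sqrt b\,|\dot\gamma|\,ds
=\int_{y_n}^{x_n}\frac{b\,ds}{\sqrt{b-|\xi|^2}}=v_\xi(x).
\]
Letting $h\to0$ proves \eqref{e:dist}.

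Now suppose that $x_n>y_n$, that $x_n$ is a Lebesgue point of $1_F$, and that
$d_A(\cdot,y)$ is differentiable at $x$. The maximizing $v_\xi$ touches
$d_A(\cdot,y)$ from below at $x$ and is differentiable there. Therefore
$|Dd_A(\cdot,y)(x)|^2=|Dv_\xi(x)|^2=b(x_n)$. The half-space $x_n<y_n$ is treated in
the same way. This proves the Eikonal equation.

Finally, letting $x_n\downarrow y_n$ in \eqref{e:dist} gives $d_A(x,y)=|x'-y'|$
when $x_n=y_n$. So $\Lip_{d_A}u\ge1$ everywhere for $u(x)=x_1$, whereas
$H(\cdot,Du)=1-\delta$ on $\R^{n-1}\times F$.
\end{proof}

\end{document}
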